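\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Uniqueness and Lipschitz Stability for 3-D Coefficient Inverse Problems
With a Single Source on a Straight Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whether one impulsive source, placed outside of a 3-D medium, determines a
coefficient of the wave equation is a long-standing question in the theory of
Coefficient Inverse Problems (CIPs). We answer it for the cylindrical wave: one
instantaneous uniform source on a straight line determines every bounded
compactly supported potential. For smooth real potentials with an a priori
bound, a finite interval of that line and a finite observation time suffice,
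and the stability is Lipschitz. We also prove that one record of a point source,
which runs along the line at any constant speed and emits a periodic signal with
infinitely many harmonics, determines an arbitrary bounded wave speed and
attenuation. Without attenuation, the latter CIP admits an exact
convexification. All data are non-overdetermined. No smallness, symmetry,
genericity or truncation is assumed.
\end{abstract}

\section{Introduction}

Klibanov \cite{K} introduced the restricted Dirichlet-to-Neumann (DN) data.
These are the Cauchy data generated by a point source which takes, one after
another, all positions in an interval of a straight line. He proved uniqueness,
H\"older stability and the global convergence of a numerical method, assuming
that a certain Fourier series with respect to the source position is finite. The
aim behind this and related works is to determine a coefficient from
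non-overdetermined data, ideally from a single measurement, when the source lies
outside of the medium. The Bukhgeim--Klibanov method \cite{BK} does not apply
here, since it needs an initial condition which vanishes nowhere in the medium.

We obtain such results in $\R^3$ for the exact equations. Instead of one
experiment for each point of the line, we use only one experiment.

First, we fire all points of the line at once, with equal strength. This
generates the standard cylindrical wave. Its Cauchy data on an arbitrarily small
part of the boundary determine any bounded complex potential (Theorem 2.1). On a
$C^2$-bounded set of smooth real potentials, Lipschitz stability holds with a
finite interval of the line and a finite observation time (Theorem 2.2). Thus,
only the integral of the restricted DN data over the source position is needed.
Uniqueness also holds for one plane wave with an arbitrarily slow transversal
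modulation (Theorem 2.3).

Second, we let one point source run along the line while it emits a periodic
signal. This determines a bounded measurable coefficient in the principal part
of the operator, without any condition on geodesics (Theorem 2.4). That
coefficient can be recovered via a strongly convex functional (Theorem 7.1).

All these results rest on one observation. In $\R^3$ the response of the medium
is meromorphic in the wavenumber $k$, whereas our incident waves have branch
points. Hence, equal data for an incident wave imply equal data for each of its
branches. For the outgoing wave $H_0^{(1)}(kr)$ this yields the data for
$J_0(kr)$, whose first front moves in exactly the opposite direction.

The closest earlier work is that of Rakesh and Salo \cite{RS1,RS2}. They
determine a smooth potential from \emph{two} measurements: two opposite plane
waves, or a point source and an incoming spherical wave. The gluing of two waves
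after a time reversal in section 4 is their idea. We need a version of it for
rough potentials and an arbitrarily short time window. For one plane wave or one
point source, uniqueness is known under smallness, genericity, analyticity or
symmetry type conditions, see \cite{RS1,RS2,Rom,St}. The recent work \cite{KLN}
treats one point source under the assumption that an associated PDE holds in
finite differences with respect to time. Single measurement theorems with
specially designed inputs, which pack infinitely many experiments into one, are
in \cite{FK,HLO,KLLY}. Theorem 2.4 is akin to these, although its signal need
not be designed. The wave of Theorems 2.1 and 2.2 has just one front.

Continuation around a logarithmic branch point is a classical tool of scattering
theory, see \cite{CH}. Section 5 is a compactness--uniqueness argument in the
spirit of \cite{BLR}. The low frequency linearization in section 6 is due to
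Lavrent'ev \cite{Lav}. Kokurin \cite{Kok} proved uniqueness for Lavrent'ev's
equation with separate sources filling a ray, and Lemma 6.2 is a discrete
counterpart of his theorem.

We do not solve the problems of one point source at rest and of one unmodulated
plane wave in $\R^3$, since those waves have no branch point. Also, the time and
the constant in Theorem 2.2 are not explicit.

Section 2 contains the statements. Sections 3 and 4 prove uniqueness for the
line and plane sources, and section 5 proves stability. Section 6 treats the
running source. Section 7 is devoted to the convexification.

\section{CIPs With a Single Source on a Line}

\subsection{Notation}

Let $x=(x_1,r\cos\theta,r\sin\theta)\in\R^3$ and let $L=\{r=0\}$ be the
$x_1$-axis. Let $\Omega$ be an open ball with
$\overline\Omega\subset\{x_3>0\}$, so that $\theta\in(0,\pi)$ on
$\overline\Omega$. Every compact subset of this half space lies in such a ball.
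Let $\Gamma$ be any nonempty open subset of $\partial\Omega$. We set
\[
\widehat u(x,k)=\int e^{ikt}u(x,t)\,dt,\qquad
G_kF(x)=\int_\Omega\frac{e^{ik|x-y|}}{4\pi|x-y|}F(y)\,dy .
\]
The operator $G_k$ is entire in $k$ and compact in $L_2(\Omega)$.

We use the analytic Fredholm theorem, the Paley--Wiener--Schwartz theorem and
standard formulas for Bessel functions \cite{W}. We also use unique
continuation: if $w\in H^2_{loc}$ satisfies $|\Delta w|\le C|w|$ in a domain and
vanishes on an open subset, then $w=0$ \cite{CK}. In particular, let $F$ have
compact support in $\Omega$. If the Cauchy data of $G_kF$ vanish on $\Gamma$,
then $G_kF=0$ outside of $\Omega$. Green's formula then gives
\begin{equation}
\int_\Omega F\phi\,dx=0\quad\text{whenever }(\Delta+k^2)\phi=0
\text{ near }\overline\Omega. \tag{2.1}
\end{equation}

\subsection{The line source}

Let $q\in L_\infty(\R^3)$ be complex valued, with compact support in $\Omega$.
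Consider the problem
\begin{equation}
u_{tt}-\Delta u+q(x)u=\delta(t)\delta(x_2)\delta(x_3),\qquad u|_{t<0}=0.
\tag{2.2}
\end{equation}
Its solution is the distribution whose transform satisfies, for large $\im k$,
\begin{equation}
\widehat u=u^0-G_k(q\widehat u),\qquad u^0=\tfrac i4H_0^{(1)}(kr). \tag{2.3}
\end{equation}
The operator $I+G_kq$ is invertible for large $\im k$, so its inverse is
meromorphic in $\C$. Hence, $\widehat u$ is meromorphic in
$\C_*=\C\setminus\{-iy:y\ge0\}$. For $k>0$ it is the usual scattering solution.

\textbf{Coefficient Inverse Problem 1 (CIP1).} \emph{Determine $q$ from the
Cauchy data $(u,\partial_nu)$ on $\Gamma\times(0,\infty)$.}

\textbf{Theorem 2.1} (uniqueness). \emph{CIP1 has at most one solution.
Moreover, $q$ is determined by $(\widehat u,\partial_n\widehat u)|_\Gamma$ for
$k$ in any set which has an accumulation point in $\C_*$, for example in any
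interval of positive wavenumbers.}

\textbf{Remark 2.1.} \emph{This also covers the parabolic problem
$u_t=\Delta u-qu$, $u(x,0)=\delta(x_2)\delta(x_3)$, with Cauchy data on
$\Gamma\times(t_1,t_2)$. These data are analytic in $t>0$, and their Laplace
transform at $p=-k^2$ gives the data of (2.3).}

Now replace the line with a finite interval:
\begin{equation}
u_{tt}-\Delta u+q(x)u=\delta(t)\int_{-\ell}^{\ell}\delta(x_1-x_0,x_2,x_3)\,dx_0,
\qquad u|_{t<0}=0. \tag{2.4}
\end{equation}
To turn the singularity $(t-r)^{-1/2}$ of the wave into $\delta(t-r)$, we use
the half derivative
\[
U(x,t)=\partial_t\int_0^t\frac{u(x,t')}{\sqrt{\pi(t-t')}}\,dt',\qquad
\widehat U=(-ik)^{1/2}\widehat u .
\]
The data for $u$ on $(0,T)$ determine those for $U$ on $(0,T)$. Denote
\[
\Sigma_T=\{(x,t):x\in\partial\Omega,\ r<t<T\},\qquad
\|U\|_T^2=\int_{\Sigma_T}\big(U^2+U_t^2+(\partial_nU)^2\big)\,dS\,dt .
\]

\textbf{Theorem 2.2} (Lipschitz stability). \emph{Let $K_0\subset\Omega$ be
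compact and let $M>0$ be arbitrary. Let $\mathcal Q$ be the set of real
$q\in C^\infty(\R^3)$ supported in $K_0$ with $\|q\|_{C^2}\le M$. There exist
$T,C>0$, depending only on $\Omega,K_0,M$, such that for
$\ell\ge T+\max_{\overline\Omega}|x_1|$ the solutions of (2.4) satisfy}
\begin{equation}
\|q_1-q_2\|_{L_2(\Omega)}\le C\|U_1-U_2\|_T,\qquad
\forall q_1,q_2\in\mathcal Q. \tag{2.5}
\end{equation}

The next theorem concerns the plane source $\delta(t)\delta(x_3)\rho(x_1)$. The
excluded case $\kappa=0$, $\rho=1$ is the fixed angle scattering problem.

\textbf{Theorem 2.3.} \emph{Let $\kappa>0$ and $\rho''+\kappa^2\rho=0$, with
$\rho(x_1)\ne0$ on $\overline\Omega$. For example, let $\rho=e^{i\kappa x_1}$.
Replace $u^0$ in (2.3) with $\rho(x_1)e^{i\mu x_3}$, where
$\mu=\sqrt{k^2-\kappa^2}$. Then the Cauchy data of $\widehat u$ on $\Gamma$, for
$k$ in any subinterval of $(\kappa,\infty)$, determine $q$.}

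\subsection{The running point source}

Let $v,\omega>0$. Let $g$ be a real $2\pi/\omega$-periodic locally integrable
function, or a locally finite measure. Assume that
\begin{equation}
g_l=\frac{\omega}{2\pi}\int_{[0,2\pi/\omega)}g(t)e^{il\omega t}dt\ne0
\quad\text{for infinitely many }l\in\mathbb Z. \tag{2.6}
\end{equation}
A pulse train and a square wave are examples. With $e_1=(1,0,0)$, consider
\begin{equation}
c(x)u_{tt}+\sigma(x)u_t-\Delta u+q(x)u=1_{t\ge0}\,g(t)\,\delta(x-vte_1),
\qquad u|_{t<0}=0. \tag{2.7}
\end{equation}
Here $c-1,\sigma,q\in L_\infty(\R^3)$ have compact supports in $\Omega$,
$c\ge const.>0$ and $\sigma\ge0$. The solution is again defined via its
transform, see section 6.

\textbf{Coefficient Inverse Problem 2 (CIP2).} \emph{Determine the coefficients
of (2.7) from $(u,\partial_nu)$ on $\Gamma\times(0,\infty)$.}

\textbf{Theorem 2.4.} \emph{Fix any $v>0$ and any $g$ satisfying (2.6).}

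(a) \emph{If $q=0$, then the data of CIP2 determine both $c$ and $\sigma$.}

(b) \emph{If $c=1$ and $\sigma=0$, then these data determine $q$.}

\section{Waves With a Front}

Let $\tau$ be one of the functions $\pm r$, $\pm x_3$. Then $|\nabla\tau|=1$. In
the variables $(x,s)$, where $s=t-\tau(x)$, the operator
$\Box=\partial_t^2-\Delta$ becomes
\[
P=-\Delta+2\T\partial_s,\qquad \T=\nabla\tau\cdot\nabla+\tfrac12\Delta\tau .
\]
For a smooth real function $Y(x,s)$,
\begin{equation}
PY\cdot Y_s=\tfrac12\partial_s|\nabla Y|^2
+\operatorname{div}\big(Y_s^2\nabla\tau-Y_s\nabla Y\big). \tag{3.1}
\end{equation}
The retarded potential takes the form
\[
\G F(x,s)=\int_\Omega\frac{F(y,s-d(x,y))}{4\pi|x-y|}\,dy,\qquad
d(x,y)=|x-y|+\tau(y)-\tau(x),
\]
where $0\le d\le2\diam\Omega$. Its transform in $s$ is
$\G_k=e^{-ik\tau}G_ke^{ik\tau}$.

\textbf{Lemma 3.1.} \emph{For $x\in\overline\Omega$, the image of the measure
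$dy/(4\pi|x-y|)$ on $\Omega$ under the map $y\mapsto d(x,y)$ has a density
bounded by $C_0=C_0(\Omega)$.}

\textbf{Proof.} Set $z_1=y_1-x_1$ and $z_3=\tau(y)-\tau(x)$. If $\tau=\pm x_3$,
set $z_2=y_2-x_2$. If $\tau=\pm r$, set
\[
z_2=2\sqrt{r(x)r(y)}\,\sin\frac{\theta(y)-\theta(x)}2 .
\]
In both cases $|z|=|x-y|$ and $d=|z|+z_3$. Since
$|\theta(y)-\theta(x)|\le const.<\pi$, the map $y\mapsto z$ is a diffeomorphism
near $\overline\Omega$, with bounds uniform in $x$. In the parabolic coordinates
\begin{equation}
z=\big(\sqrt{\xi\xi'}\cos\alpha,\ \sqrt{\xi\xi'}\sin\alpha,\ (\xi-\xi')/2\big)
\tag{3.2}
\end{equation}
we have $d=\xi$, $dz/|z|=\frac12d\xi\,d\xi'd\alpha$ and
$0\le\xi'\le2\diam\Omega$. $\square$

For $\eta>0$ let $X_\eta$ be the space of functions on $\Omega\times\R$
vanishing for $s<0$, with the norm $\|e^{-\eta s}F\|_{L_\infty}$. By Lemma 3.1,
\begin{equation}
\|\G(b(x)\delta(s))\|_{L_\infty}\le C_0\|b\|_{L_\infty},\qquad
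\|\G\|_{X_\eta\to X_\eta}\le\frac{C_0}\eta,\qquad
\|\G_k\|\le\frac{C_0}{\im k}. \tag{3.3}
\end{equation}
The last bound holds in $L_\infty(\Omega)$ for $\im k>0$. It also holds in
$L_2(\Omega)$ by Schur's test, since exchanging $x$ and $y$ amounts to replacing
$\tau$ with $-\tau$. Next, the symbol of $-\Delta-k^2$ satisfies
$\big||\xi|^2-k^2\big|\ge\im k\cdot\max(|\xi|,|k|)$. Hence, on each line
$\im k=\eta>0$,
\begin{equation}
|k|\,\|G_k\|_{L_2\to L_2}+\|G_k\|_{L_2\to H^1}\le C(\eta). \tag{3.4}
\end{equation}

\textbf{Definition 3.1.} \emph{A function $u(x,k)$ has the front $\tau$ with the
amplitude $a\in L_\infty(\Omega)$ if two conditions hold. First, $e^{-ik\tau}u$
is a bounded holomorphic $L_\infty(\Omega)$-valued function in a half plane
$\im k>\eta$. Second, for some $\varepsilon>0$, its inverse transform equals
$a(x)\delta(s)+\beta(x,s)$ for $s<\varepsilon$, where $\beta$ is bounded and
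vanishes for $s<0$.}

\textbf{Lemma 3.2.} \emph{If $u^0$ has the front $\tau$ with the amplitude $a$,
then so does $(I+G_kq)^{-1}u^0$, for any $q\in L_\infty(\Omega)$.}

\textbf{Proof.} Write $e^{-ik\tau}u^0=a+\widehat\beta^{\,0}+R$, where $\beta^0$
is bounded and $R$ is the transform of a distribution supported in
$s\ge\varepsilon$. Take $\eta>2C_0\|q\|_{L_\infty}$. By (3.3), the equation
\begin{equation}
\beta+\G(q\beta)=\beta^0-\G(qa\delta) \tag{3.5}
\end{equation}
has a unique solution $\beta\in X_\eta$. For large $\im k$,
\[
e^{-ik\tau}(I+G_kq)^{-1}u^0=a+\widehat\beta+(I+\G_kq)^{-1}R .
\]
The operator $(I+\G_kq)^{-1}$ is bounded and holomorphic there. By the
Paley--Wiener--Schwartz theorem, the last term is again the transform of a
distribution supported in $s\ge\varepsilon$. $\square$

\textbf{Lemma 3.3.} \emph{The functions}
\begin{equation}
u^0_+=(-ik)^{1/2}\,\tfrac i4H_0^{(1)}(kr),\qquad
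u^0_-=(-ik)^{1/2}\,\tfrac12J_0(kr) \tag{3.6}
\end{equation}
\emph{have the fronts $r$ and $-r$, with the same amplitude
$a=(8\pi r)^{-1/2}$. The functions $\rho e^{\pm i\mu x_3}$ have the fronts
$\pm x_3$, with the same amplitude $\rho$.}

\textbf{Proof.} The functions $e^{\mp ikr}u^0_\pm$ are bounded for $\im k>1$ by
the asymptotics of Bessel functions. The integral representations of $H_0^{(1)}$
and $J_0$ give
\[
e^{\mp ikr}u^0_\pm=\frac{(-ik)^{1/2}}{2\pi}\int_0^\infty
e^{iks}s^{-1/2}(2r\pm s)_+^{-1/2}ds .
\]
Write $(-ik)^{1/2}=(-ik)(-ik)^{-1/2}$, and recall that $(-ik)^{-1/2}$ is the
transform of $(\pi s)_+^{-1/2}$. Thus, the inverse transform is
$\partial_s(1_{s>0}A_\pm)$, where
\begin{equation}
A_\pm(x,s)=\frac1{2\pi^{3/2}}\int_0^1
\frac{(2r\pm sy)_+^{-1/2}}{\sqrt{y(1-y)}}\,dy . \tag{3.7}
\end{equation}
Both functions are smooth for $0\le s<2r$ and equal $(8\pi r)^{-1/2}$ at $s=0$.

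The function $\rho e^{\pm i(\mu-k)x_3}$ is holomorphic at $k=\infty$ and equals
$\rho$ there. Its inverse transform is therefore $\rho\delta(s)$ plus $1_{s>0}$
times an entire function of $s$. $\square$

\section{Uniqueness for the Line and Plane Sources}

\subsection{The Carleman estimate}

Let $\psi(x)=|x|^2/2$ and $\varphi(x,s)=\psi(x)-\gamma s^2$. Note that
$0\notin\overline\Omega$.

\textbf{Lemma 4.1.} \emph{There exist $\gamma,\lambda_0,C>0$ such that for all
$\lambda\ge\lambda_0$ and all $Y\in C_0^\infty(\Omega\times(-1,1))$}
\begin{equation}
\lambda^3\|e^{\lambda\varphi}Y\|_{L_2}^2
+\|e^{\lambda\psi}\T Y(\cdot,0)\|_{L_2(\Omega)}^2
\le C\|e^{\lambda\varphi}PY\|_{L_2}^2. \tag{4.1}
\end{equation}

\textbf{Proof.} We may take $Y$ real. Work first in the variables $(x,t)$. Let
$w=e^{\lambda\varphi}Y$. Then $-e^{\lambda\varphi}\Box Y=S_1w+S_2w$, where
\[
S_1=-\Box+\lambda^2(|\nabla\varphi|^2-\varphi_t^2),\qquad
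S_2=-\lambda(2\nabla\varphi\cdot\nabla-2\varphi_t\partial_t-\Box\varphi).
\]
Let $w^\sharp=(\nabla w,-w_t)$ and let $\varphi''$ be the Hessian in $(x,t)$.
Integration by parts gives
\begin{align*}
2(S_1w,S_2w)&=\int\big[4\lambda\varphi''(w^\sharp,w^\sharp)
+4\lambda^3\varphi''(\varphi^\sharp,\varphi^\sharp)w^2
-\lambda(\Box^2\varphi)w^2\big],\\
2\lambda(S_1w,w)&=\int\big[2\lambda(w_t^2-|\nabla w|^2)
+2\lambda^3(|\nabla\varphi|^2-\varphi_t^2)w^2\big].
\end{align*}
The derivatives of $\varphi-\psi$ which occur here are $O(\gamma)$. Hence, the
sum of the right hand sides is at least
\[
\int\big[\lambda(2-C\gamma)(|\nabla w|^2+w_t^2)
+\lambda^3(6|x|^2-C\gamma)w^2-C\lambda w^2\big].
\]
The sum of the left hand sides is at most $\|S_1w+S_2w\|^2+\lambda^2\|w\|^2$.
Fix a small $\gamma$ and return to the variables $(x,s)$. For large $\lambda$,
\begin{equation}
\lambda\|e^{\lambda\varphi}\nabla_{x,s}Y\|^2
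+\lambda^3\|e^{\lambda\varphi}Y\|^2\le C\|e^{\lambda\varphi}PY\|^2. \tag{4.2}
\end{equation}
Multiply (3.1) by $e^{2\lambda\varphi}$ and integrate over $s>0$. Also,
integrate $\partial_s(e^{2\lambda\varphi}Y^2)$ over $s>0$. We obtain
\[
\int_\Omega e^{2\lambda\psi}\big(|\nabla Y|^2+Y^2\big)(x,0)\,dx
\le C\int e^{2\lambda\varphi}\big[(PY)^2+\lambda|\nabla_{x,s}Y|^2
+\lambda Y^2\big]dx\,ds .
\]
This and (4.2) imply (4.1). $\square$

\subsection{Two opposite fronts}

Let $q_1,q_2\in L_\infty$ and $f\in L_2$ have compact supports in $\Omega$.
Define
\begin{equation}
D(k)h=G_k(I+q_1G_k)^{-1}\big[f\,(I+G_kq_2)^{-1}h\big],\qquad
h\in L_\infty(\Omega). \tag{4.3}
\end{equation}
Let $N(k)h$ be the Cauchy data of $D(k)h$ on $\Gamma$. Both operators are
meromorphic in $\C$. If $f=q_1-q_2$, then $D(k)u^0=\widehat u_2-\widehat u_1$. A
general $f$ is needed in section 5.

\textbf{Theorem 4.1.} \emph{Let $u^0_\pm$ have the fronts $\pm\tau$ with the
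same amplitude $a$, where $|a|\ge const.>0$. If $N(k)u^0_\pm=0$ for all large
$\im k$, then $f=0$.}

\textbf{Proof.} Suppose that $f\ne0$. Let $K\subset\Omega$ be the convex hull of
its essential support.

\emph{Step 1. Equations in the time domain.} The functions $w_\pm=D(k)u^0_\pm$
vanish outside of $\Omega$ and satisfy
\[
(-\Delta-k^2+q_1)w_\pm=f\,(I+G_kq_2)^{-1}u^0_\pm .
\]
By unique continuation, they vanish outside of $K$. By (3.3) and (3.4), the
functions $e^{\mp ik\tau}w_\pm$ are bounded in $L_2(\Omega)$ in an upper half
plane and are $O(1/|k|)$ on each horizontal line in it. Hence, their inverse
transforms $Z_\pm(x,s)$ are locally square integrable and are supported in
$K\times[0,\infty)$. By Lemma 3.2, there exist $\varepsilon\in(0,1)$ and bounded
functions $\beta_\pm$, vanishing for $s<0$, such that
\begin{equation}
(-\Delta\pm2\T\partial_s+q_1)Z_\pm=f\big(a\delta(s)+\beta_\pm\big),
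\qquad s<\varepsilon. \tag{4.4}
\end{equation}

\emph{Step 2. We show that $\T Z_\pm\in L_2(\Omega\times(-\infty,\varepsilon))$.}
By symmetry, consider $Z_+$. Let $Z$ be its convolution in $s$ with a mollifier
supported in $(0,1/j)$. By (4.4) and elliptic regularity, $Z$ is a smooth
function of $s<\varepsilon$ with values in $H^2$. It vanishes for $s\le0$ and
for $x\notin K$. Also, $PZ$ is bounded in $L_1(0,\varepsilon;L_2(\Omega))$
uniformly in $j$. For a constant $\Lambda>0$,
\begin{align*}
-\re\int e^{-\Lambda\tau}\Delta Z\,\T\overline Z\,dx
={}&\int e^{-\Lambda\tau}\Big[\frac\Lambda2|\nabla Z|^2
-\Lambda|\nabla\tau\cdot\nabla Z|^2+\tau''(\nabla Z,\nabla\overline Z)\Big]dx\\
&+\frac12\re\int\overline Z\,\nabla Z\cdot
\nabla(e^{-\Lambda\tau}\Delta\tau)\,dx .
\end{align*}
Fix $\Lambda>2\max_{\overline\Omega}|\tau''|+2$. Then this expression is at
least $-C(\|\T Z\|^2+\|Z\|^2)$, with norms in $L_2(\Omega)$. Multiplying $PZ$ by
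$e^{-\Lambda\tau}\T\overline Z$ and integrating, we obtain
\[
\frac d{ds}\int e^{-\Lambda\tau}|\T Z|^2dx
\le C\big(\|\T Z\|^2+\|Z\|^2+\|PZ\|\,\|\T Z\|\big).
\]
Gronwall's inequality bounds $\|\T Z(\cdot,s)\|$ uniformly in $s<\varepsilon$
and $j$. The claim follows as $j\to\infty$.

\emph{Step 3. Gluing.} Let $\zeta\in C_0^\infty(-\varepsilon,\varepsilon)$ equal
1 for $|s|\le\varepsilon/2$. Set
\[
W(x,s)=Z_+(x,s)-Z_-(x,-s),\qquad \beta(x,s)=\beta_+(x,s)-\beta_-(x,-s),
\]
and $Y=\zeta W$. The two terms $fa\delta(s)$ in (4.4) cancel. Hence,
\begin{equation}
PY=-q_1Y+\zeta f\beta+2\zeta'\T W\in L_2. \tag{4.5}
\end{equation}
On the other hand, $1_{s>0}Y=\zeta Z_+$, so that
\begin{equation}
P(1_{s>0}Y)=1_{s>0}PY+fa\delta(s). \tag{4.6}
\end{equation}
Mollify $Y$ in the variables $(x,t)$, in which $P$ has constant coefficients.
This gives $Y_j\in C_0^\infty(\Omega\times(-1,1))$ with $Y_j\to Y$ and
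$PY_j\to PY$ in $L_2$. We have
\[
P(1_{s>0}Y_j)=1_{s>0}PY_j+2\T Y_j(\cdot,0)\,\delta(s).
\]
Comparison with (4.6) shows that $2\T Y_j(\cdot,0)\to fa$ as distributions.
Apply (4.1) to $Y_j$ and use the lower semicontinuity of the norm:
\begin{equation}
\lambda^3\|e^{\lambda\varphi}Y\|^2+\tfrac14\|e^{\lambda\psi}fa\|^2
\le C\|e^{\lambda\varphi}PY\|^2. \tag{4.7}
\end{equation}

\emph{Step 4. Conclusion.} Let $m=\max_K\psi$ and $m'=m-\gamma\varepsilon^2/4$.
We have $\varphi\le m'$ on the support of $\zeta'\T W$, and
$\int e^{-2\lambda\gamma s^2}ds=C\lambda^{-1/2}$. By (4.5), the right hand side
of (4.7) is at most
\[
C\big(\|e^{\lambda\varphi}Y\|^2+\lambda^{-1/2}\|e^{\lambda\psi}f\|^2
+e^{2\lambda m'}\big).
\]
For large $\lambda$ the first two terms are absorbed by the left hand side.
Thus, $\|e^{\lambda(\psi-m')}f\|$ stays bounded as $\lambda\to\infty$. Hence,
$f=0$ almost everywhere in $\{\psi>m'\}$. But $\psi$ is convex, so it attains
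the value $m>m'$ on the essential support of $f$. This is a contradiction.
$\square$

\subsection{The branch point}

\textbf{Lemma 4.2.} \emph{Let $k_0\in\R$, and let $b(k)$ be $\log(k-k_0)$ or
$\sqrt{k-k_0}$. Suppose that, in a disk centered at $k_0$, an operator function
$N$ is meromorphic and vector functions $h_1,h_2$ are holomorphic. If
$N(h_1+bh_2)=0$ in the upper half of the disk, then $Nh_1=Nh_2=0$.}

\textbf{Proof.} If $Nh_2\not\equiv0$, take a continuous linear functional $\Phi$
with $\Phi(Nh_2)\not\equiv0$. Then $b=-\Phi(Nh_1)/\Phi(Nh_2)$ extends
meromorphically to the disk, which is false. Hence, $Nh_2=0$, and so $Nh_1=0$.
$\square$

\textbf{Corollary 4.1.} \emph{Let $N$ be as in section 4.2. If
$N(k)H_0^{(1)}(kr)=0$ on a set with an accumulation point in $\C_*$, then
$f=0$.}

\textbf{Proof.} The equality extends to $\C_*$. We have
\[
H_0^{(1)}(kr)=\frac{2i}\pi J_0(kr)\log k+h_1(x,k),
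\]
where $h_1$ is entire in $k$. By Lemma 4.2, $N(k)J_0(kr)=0$ near $k=0$, and
therefore for all $k$. Apply Lemma 3.3 and Theorem 4.1. $\square$

\textbf{Proof of Theorem 2.1.} Apply Corollary 4.1 with $f=q_1-q_2$. $\square$

\textbf{Proof of Theorem 2.3.} Let $f=q_1-q_2$. By analytic continuation,
$N(k)(\rho e^{i\mu x_3})=0$ for $\im k>0$. We have
\[
\rho e^{\pm i\mu x_3}=\rho\cos\mu x_3
\pm i\sqrt{k-\kappa}\,\sqrt{k+\kappa}\;\rho\,\frac{\sin\mu x_3}\mu .
\]
The functions $\rho\cos\mu x_3$ and $\rho\mu^{-1}\sin\mu x_3$ are entire in $k$.
By Lemma 4.2 with $k_0=\kappa$, the operator $N(k)$ annihilates both. Hence,
$N(k)(\rho e^{-i\mu x_3})=0$. Apply Lemma 3.3 and Theorem 4.1. $\square$

\section{Lipschitz Stability}

If $\ell\ge T+\max_{\overline\Omega}|x_1|$, then the solutions of (2.2) and
(2.4) coincide near $\overline\Omega\times(0,T)$, by the finite speed of
propagation. So it suffices to prove (2.5) for (2.2). In this section $\tau=r$
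and $a=(8\pi r)^{-1/2}$, so that $\T a=0$. We write $\int_0^rq\,dr'$ for the
integral along the perpendicular from $L$ to $x$. Let $\beta^0=\partial_sA_+$,
see (3.7). Both $\beta^0$ and $\beta^0_s$ are bounded for $s\ge0$.

\textbf{Lemma 5.1.} \emph{Let $q\in\mathcal Q$. Then
$U=a\delta(t-r)+1_{t>r}\beta(x,t-r)$, where
$\beta\in C^\infty(\overline\Omega\times[0,\infty))$. Moreover, with $C$ and
$\eta>2C_0M$ depending only on $\Omega,K_0,M$,}
\begin{equation}
\beta(x,0)=\beta^0(x,0)-\frac a2\int_0^rq\,dr',\qquad
|\beta|+|\beta_s|\le Ce^{\eta s}. \tag{5.1}
\end{equation}

\textbf{Proof.} The smoothness follows from the standard progressing wave
expansion \cite{Fr}. One solves the transport equations for the scattered wave
along the rays issuing from $L$, with zero values near $L$, and sums the series
by Borel's lemma. The remainder solves the equation with a smooth right hand
side supported in $t\ge r$. The first transport equation is
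$2\T(\beta-\beta^0)(\cdot,0)=-qa$, which gives the formula in (5.1).

The function $\beta$ solves (3.5), so its bound follows from (3.3).
Differentiating (3.5), we obtain for $s>0$
\begin{equation}
\beta_s+\G(q\beta_s)=\beta^0_s-\partial_s\G(qa\delta)
-\G\big(q\beta(\cdot,0)\delta\big). \tag{5.2}
\end{equation}
In the coordinates (3.2),
\[
\G(qa\delta)(x,s)=\frac1{8\pi}\int_0^{2\diam\Omega}\!\!\int_0^{2\pi}
Q(z)\big|_{\xi=s}\,d\alpha\,d\xi',\qquad
Q=qa\,\Big|\det\frac{\partial y}{\partial z}\Big| .
\]
Here $Q$, extended by zero, is bounded in $C^2$. By Green's formula, the
derivative of its circular mean with respect to $z_1^2+z_2^2=s\xi'$ is bounded
by $\frac14\max|Q_{z_1z_1}+Q_{z_2z_2}|$. Hence, the right hand side of (5.2) is
bounded. Since $\G$ is causal and $\beta_s$ is locally bounded, (3.3) gives the
bound for $\beta_s$. $\square$

\textbf{Proof of Theorem 2.2.} Suppose that (2.5) fails for $T=C=j$, for each
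$j=1,2,\dots$. Let $q_{1,j}\ne q_{2,j}$ be the corresponding potentials. Set
\[
f_j=\frac{q_{1,j}-q_{2,j}}{\|q_{1,j}-q_{2,j}\|_{L_2}},\qquad
w_j=\frac{U_{2,j}-U_{1,j}}{\|q_{1,j}-q_{2,j}\|_{L_2}},\qquad
Z_j(x,s)=w_j(x,s+r).
\]
Then $\|f_j\|_{L_2}=1$, and $\|w_j\|_T\to0$ for every fixed $T$. Let $\beta_j$
be the function of Lemma 5.1 for $q_{2,j}$. The function $Z_j$ vanishes for
$s<0$, is smooth for $s\ge0$, and
\begin{equation}
PZ_j=f_j\beta_j-q_{1,j}Z_j\quad(s>0),\qquad
Z_j(\cdot,0)=\frac a2\int_0^rf_j\,dr'. \tag{5.3}
\end{equation}
Passing to a subsequence, let $q_{1,j}\to q_1$ and $q_{2,j}\to q_2$ uniformly,
and let $f_j\to f$ weakly in $L_2$. Let $D,N$ correspond to $q_1,q_2,f$. We take
all transforms on the line $\im k=2\eta$.

\emph{Step 1. We show that $f=0$.} We have $\widehat w_j=G_kF_j$, where
\[
F_j=(I+q_{1,j}G_k)^{-1}\big[f_j(I+G_kq_{2,j})^{-1}u^0_+\big].
\]
The functions $F_j$ are supported in $K_0$. By (3.3), they are bounded in $L_2$
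uniformly in $j$ and $k$. For each $k$ they converge weakly. Hence, the Cauchy
data of $\widehat w_j$ on $\Gamma$ are $O(|k|)$ and converge to $N(k)u^0_+$ for
each $k$. So the Cauchy data of $w_j$ converge, as distributions, to the inverse
transform of $N(k)u^0_+$.

On the other hand, these distributions are
\[
1_{t>r}w_j\qquad\text{and}\qquad
1_{t>r}\partial_nw_j-(\partial_nr)\,Z_j(x,0)\,\delta(t-r).
\]
They tend to zero, because $\|w_j\|_T\to0$ and
$\|Z_j(\cdot,0)\|_{L_2(\partial\Omega)}\le C\|w_j\|_T$ for large $T$. Thus,
$N(k)u^0_+=0$, and $f=0$ by Corollary 4.1.

\emph{Step 2. Strong convergence away from the front.} Now $F_j\to0$ weakly.
Since $G_k:L_2(\Omega)\to H^1(\Omega)$ is compact, $\widehat w_j\to0$ for each
$k$. Also, $\|\widehat w_j\|_{L_2(\Omega)}\le C/|k|$ by (3.4). By Plancherel's
theorem and dominated convergence,
\begin{equation}
Z_j\to0\quad\text{in }L_2(\Omega\times(0,S)),\qquad\forall S>0. \tag{5.4}
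\end{equation}
Write
\[
\widehat w_j=G_k(f_jae^{ikr})+\widehat y_j,\qquad
\widehat y_j=G_k\big(f_je^{ikr}\widehat\beta_j-q_{1,j}\widehat w_j\big).
\]
For each $k$, both $\widehat w_j$ and $G_k(f_jae^{ikr})$ tend to zero in
$H^1(\Omega)$, and so does $\widehat y_j$. By (5.1),
$|\widehat\beta_j|\le C/|k|$. Hence, (3.4) gives
\[
\|\widehat y_j\|_{H^1(\Omega)}+|k|\,\|\widehat y_j\|_{L_2(\Omega)}\le C/|k| .
\]
Therefore, $y_j\to0$ in $H^1$ on bounded subsets of $\Omega\times\R$. The
remaining part of $Z_j$ is $\G(f_ja\delta)$, which vanishes for
$s>S_0:=2\diam\Omega$. Thus,
\begin{equation}
Z_j\to0\quad\text{in }H^1(\Omega\times(S_0,S_0+1)). \tag{5.5}
\end{equation}

\emph{Step 3. Strong convergence on the front.} Let $\zeta(s)$ be smooth, with
$\zeta=1$ for $s\le S_0$ and $\zeta=0$ for $s\ge S_0+1$. Multiply (3.1) for
$Z_j$ by $\zeta$ and integrate over $\Omega\times(0,\infty)$. Since
$\nabla w_j=\nabla Z_j-\partial_sZ_j\nabla r$, we obtain
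\begin{align*}
\frac12\|\nabla Z_j(\cdot,0)\|^2={}&-\frac12\iint\zeta'|\nabla Z_j|^2
-\int_0^\infty\!\!\int_{\partial\Omega}\zeta\,\partial_tw_j\,\partial_nw_j\\
&-\iint\zeta\,(f_j\beta_j-q_{1,j}Z_j)\,\partial_sZ_j .
\end{align*}
The first term on the right tends to zero by (5.5). So does the second, since
$\|w_j\|_T\to0$. Integrate the third by parts in $s$, using that $f_j$ and
$q_{1,j}$ do not depend on $s$. By (5.1) and (5.4),
\begin{equation}
\|\nabla Z_j(\cdot,0)\|^2\le C\|Z_j(\cdot,0)\|+C\|Z_j(\cdot,0)\|^2+o(1),
\tag{5.6}
\end{equation}
with norms in $L_2(\Omega)$. By (5.3), $Z_j(\cdot,0)\to0$ weakly in
$L_2(\Omega)$. By (5.6), this sequence is bounded in $H^1(\Omega)$, so it tends
to zero strongly in $L_2(\Omega)$. By (5.6) again, it tends to zero in
$H^1(\Omega)$. Hence, $f_j=2a^{-1}\T Z_j(\cdot,0)\to0$ in $L_2(\Omega)$. This
contradicts $\|f_j\|_{L_2}=1$. $\square$

\section{The Running Point Source}

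The transform of (2.7) is the equation in (2.3), in which $q$ and $u^0$ are
replaced with
\begin{equation}
q-ik\sigma-k^2(c-1),\qquad
u^0(x,k)=\int_{[0,\infty)}e^{ikt}g(t)
\frac{e^{ik|x-vte_1|}}{4\pi|x-vte_1|}\,dt. \tag{6.1}
\end{equation}
For large $\im k$, the Lax--Milgram lemma gives a unique solution, polynomially
bounded in $k$. The function $u^0$ is holomorphic for $\im k>0$. We first find
its branch points on the real axis. Introduce the function
\[
B(x;\kappa,k)=e^{i\kappa x_1}J_0\big(r\sqrt{k^2-\kappa^2}\big),
\]
which is entire in $(\kappa,k)$. Denote
\[
k_l=\frac{l\omega}{1+v},\qquad
B_l(x,k)=B\Big(x;\frac{k-l\omega}v,k\Big).
\]

\textbf{Lemma 6.1.} \emph{For each $l\in\mathbb Z$, the
$C^1(\overline\Omega)$-valued function}
\[
u^0(\cdot,k)+\frac{g_l}{4\pi v}\,B_l(\cdot,k)\log(k-k_l),\qquad\im k>0,
\]
\emph{extends holomorphically to a disk centered at $k_l$.}

\textbf{Proof.} Fix $t_0$ with $vt_0>1+\max_{\overline\Omega}(|x_1|+r)$. For
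$t\ge t_0$, Sommerfeld's formula reads
\[
\frac{e^{ik|x-vte_1|}}{|x-vte_1|}=\int_0^\infty e^{i(k+ip)vt}B(x;-k-ip,k)\,dp .
\]
It is classical for $k\in i(0,\infty)$. It extends to all $k$, because
\begin{equation}
|B(x;-k-ip,k)|\le e^{(p+|k|)(|x_1|+r)}. \tag{6.2}
\end{equation}
Derivatives in $x$ only add polynomial factors to this bound. The part $t<t_0$
of the integral (6.1) is entire in $k$. The remaining part equals
\begin{equation}
\frac1{4\pi}\int_0^\infty\widetilde g\big((1+v)k+ivp\big)B(x;-k-ip,k)\,dp,
\tag{6.3}
\end{equation}
where, by periodicity,
\[
\widetilde g(z)=\int_{[t_0,\infty)}e^{izt}g(t)\,dt
=\frac1{1-e^{2\pi iz/\omega}}\int_{[t_0,t_0+2\pi/\omega)}e^{izt}g(t)\,dt .
\]
The function $\widetilde g$ is meromorphic. Its poles lie in $\omega\mathbb Z$
and are simple, and its residue at $l\omega$ is $ig_l$.

Let $k$ be close to $k_l$. For $p\ge1$ the factor $\widetilde g$ in (6.3) is
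$O(e^{-vpt_0})$. By (6.2), this part of the integral is holomorphic near $k_l$.
Let $p_*=i(1+v)(k-k_l)/v$, so that $-k-ip_*=(k-l\omega)/v$. For $p\in[0,1]$ the
integrand in (6.3) is
\[
\frac{g_l\,B_l(x,k)}{v(p-p_*)}
\]
plus a function holomorphic in $(p,k)$ near $[0,1]\times\{k_l\}$. Finally,
$\int_0^1(p-p_*)^{-1}dp=\log(1-p_*)-\log(-p_*)$ for $\im k>0$. $\square$

\textbf{Lemma 6.2.} \emph{Let $f\in L_1(\Omega)$. Suppose that, for a sequence
of real $\kappa\to+\infty$,}
\[
\int_\Omega f\,e^{i\kappa x_1}I_0(\kappa r)\,\phi\,dx=0
\]
\emph{for all $\phi$ harmonic near $\overline\Omega$. Then $f=0$.}

\textbf{Proof.} Fix $\lambda,\nu\in\R$ and take
$\phi=e^{-i(\kappa+\lambda)x_1+i\nu\theta}K_\nu((\kappa+\lambda)r)$. This
function is harmonic in $\{x_3>0\}$. As $z\to+\infty$,
\[
I_0(z)\sim\frac{e^z}{\sqrt{2\pi z}}\sum_j\frac{(-1)^ja_j(0)}{z^j},\qquad
K_\nu(z)\sim\sqrt{\frac\pi{2z}}\,e^{-z}\sum_j\frac{a_j(\nu)}{z^j},
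\]
where $a_0=1$ and $a_j$ is a polynomial of degree exactly $2j$. Hence, uniformly
in $\Omega$,
\[
2\sqrt{\kappa(\kappa+\lambda)}\,I_0(\kappa r)K_\nu((\kappa+\lambda)r)
\sim\frac{e^{-\lambda r}}r\sum_j\frac{p_j(1/r)}{\kappa^j}.
\]
Here $p_j$ is a polynomial of degree at most $j$, whose coefficients depend on
$\lambda,\nu$. Its coefficient at $r^{-j}$ is
$b_j(\nu)=\sum_{m\le j}(-1)^ma_m(0)a_{j-m}(\nu)$, a polynomial of degree exactly
$2j$. Denote
\[
M_j(\lambda,\nu)=\int_\Omega f\,e^{-i\lambda x_1+i\nu\theta}
e^{-\lambda r}r^{-j}\,dx_1\,dr\,d\theta .
\]
Each coefficient in the asymptotic expansion of the vanishing integral is zero.
Thus, if $M_0,\dots,M_{j-1}$ vanish identically, then $b_jM_j=0$, and so $M_j=0$
by continuity in $\nu$. By induction, all $M_j$ vanish. By the Weierstrass
theorem, $e^{-\lambda r}r^{-j}$ can now be replaced with any continuous function
of $r$. So the Fourier transform of $f$ in the variables $(x_1,r,\theta)$ is
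zero. $\square$

\textbf{Proof of Theorem 2.4.} Consider two media with the same data. In (4.3),
use their two $k$-dependent potentials (6.1), and let $f$ be the difference of
these. Then $N(k)$ is still meromorphic in $\C$, and $N(k)u^0=0$ for $\im k>0$.
By Lemmas 6.1 and 4.2,
\begin{equation}
N(k)B_l(\cdot,k)=0\quad\text{for all }k,\text{ whenever }g_l\ne0. \tag{6.4}
\end{equation}
Since $g$ is real, there are infinitely many such $l$ of each sign.

(a) Both potentials are $O(k)$ as $k\to0$. Hence,
\[
D(k)B_l=-ikG_0\big[(\sigma_1-\sigma_2)B_l(\cdot,0)\big]+O(k^2).
\]
Here $B_l(x,0)=e^{i\kappa x_1}I_0(\kappa r)$ with $\kappa=-l\omega/v$. By (6.4),
(2.1) and Lemma 6.2, $\sigma_1=\sigma_2$. Then
\[
D(k)B_l=-k^2G_0\big[(c_1-c_2)B_l(\cdot,0)\big]+O(k^3),
\]
and the same argument gives $c_1=c_2$.

(b) Now $f=q_1-q_2$. Fix $\alpha\in(\pi/2,\pi)$, $\lambda\in\R$ and
$m\in\mathbb Z$. Let $l\to+\infty$ in (6.4), with $k=l\omega/(1-v\cos\alpha)$.
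Then $B_l=e^{i\kappa x_1}J_0(\mu r)$, where $\kappa=k\cos\alpha$ and
$\mu=k\sin\alpha$. In (2.1) take
\[
\phi=e^{-i(\kappa+\lambda)x_1+im\theta}H_m^{(2)}(\mu'r),\qquad
\mu'=\sqrt{k^2-(\kappa+\lambda)^2}=\mu-\lambda\cot\alpha+o(1).
\]
Both $B_l$ and $\phi$ are $O(k^{-1/2})$. For real $k\to\infty$, the norm of
$G_k$ in $L_2(\Omega)$ is $O(1/k)$ \cite[Theorem 3.1]{DZ}. Hence, (4.3) and
(2.1) give $\int fB_l\phi\,dx=O(k^{-2})$. Next,
\[
J_0(\mu r)H_m^{(2)}(\mu'r)=\frac{i^m}{\pi r\sqrt{\mu\mu'}}
\big(e^{i(\mu-\mu')r}+ie^{-i(\mu+\mu')r}\big)+O(k^{-2}).
\]
Multiply by $k$ and use the Riemann--Lebesgue lemma. We obtain
\[
\int_\Omega f\,e^{i\lambda(r\cot\alpha-x_1)+im\theta}\,dx_1\,dr\,d\theta=0 .
\]
For each $m$, the Fourier transform in $(x_1,r)$ of the $m$-th angular
coefficient of $f$ is entire, and it vanishes on an open subset of $\R^2$. Thus,
$f=0$. $\square$

\section{Convexification and Some Numerical Considerations}

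Consider CIP2 with $q=\sigma=0$. The data depend on $c$ nonlinearly.
Nevertheless, $c$ can be recovered from them by \emph{linear} filters, which
minimize strongly convex functionals.

Fix a compact set $K_0\subset\Omega$ and arbitrary numbers $0<c_-\le1\le c_+$.
Let $\mathcal C$ be the set of measurable $c$ with $c_-\le c\le c_+$ and $c=1$
outside of $K_0$. Let $d_c$ be the Cauchy data on $\Gamma$ of $\widehat u-u^0$ at
$k=iy$, $1<y<2$. These form a bounded subset of the real Hilbert space
$H=L_2(\Gamma\times(1,2))^2$. Fix a real test function $\chi\in L_2(\Omega)$ and
a noise level $\varsigma>0$. As in the theory of optimal recovery \cite{MR}, set
\begin{equation}
J_\varsigma(h)=\sup_{c\in\mathcal C}
\Big((h,d_c)_H-\int_\Omega\chi\,(c-1)\,dx\Big)^2+\varsigma^2\|h\|_H^2. \tag{7.1}
\end{equation}

\textbf{Theorem 7.1} (global convergence without truncation). \emph{The
functional $J_\varsigma$ is strongly convex on $H$ and has a unique minimizer
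$h_\varsigma$. For all $c\in\mathcal C$ and all $d\in H$ with
$\|d-d_c\|_H\le\varsigma$,}
\begin{equation}
\Big|(h_\varsigma,d)_H-\int_\Omega\chi\,(c-1)\,dx\Big|
\le\sqrt{2J_\varsigma(h_\varsigma)}. \tag{7.2}
\end{equation}
\emph{Furthermore, $J_\varsigma(h_\varsigma)\to0$ as $\varsigma\to0$.}

\textbf{Proof.} The first term in (7.1) is convex and continuous, which gives
the first claim. Estimate (7.2) follows from the triangle inequality. It remains
to show that the function $c\mapsto\int\chi(c-1)dx$ is a uniform limit on
$\mathcal C$ of functions $c\mapsto(h,d_c)_H$.

The set $\mathcal C$ is compact in the weak$^*$ topology of $L_\infty$. The
embedding $H^1(\Omega)\subset L_2(\Omega)$ and the operator
$G_k:L_2(\Omega)\to H^1(\Omega)$ are compact. Hence,
$E(c,k)=I-k^2G_k(c-1)$ is norm continuous in $(c,k)$ as an operator in
$H^1(\Omega)$. It is invertible for $\im k\ge0$. For real $k\ne0$ this follows
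from Rellich's lemma and unique continuation \cite{CK}. By compactness, $E(c,k)$
is invertible for all $c\in\mathcal C$ and all $k$ in a connected neighborhood
of $\{\im k\ge0\}$. Let $N_c(k)$ be the composition of
$k^2G_k(c-1)E(c,k)^{-1}$ with taking Cauchy data on $\Gamma$. In that
neighborhood, $N_c(k)$ is continuous in $(c,k)$ and holomorphic in $k$. Also,
$d_c=N_c(iy)u^0$.

Let a finite signed measure $\mathfrak m$ on $\mathcal C$ annihilate all
functions $(h,d_c)_H$. Set $N(k)=\int N_c(k)\,d\mathfrak m(c)$. Then $N(k)u^0=0$
for $k\in i(1,2)$, and therefore for $\im k>0$. Lemmas 6.1 and 4.2 give (6.4) in
that neighborhood. Let $f=\int(c-1)\,d\mathfrak m(c)$, a weak$^*$ integral. The
coefficient at $k^2$ in (6.4) shows that $G_0[fB_l(\cdot,0)]$ has zero Cauchy
data on $\Gamma$. By (2.1) and Lemma 6.2, $f=0$. Thus, $\mathfrak m$ annihilates
$\int\chi(c-1)dx$ as well. The Hahn--Banach theorem completes the proof.
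$\square$

The filter $h_\varsigma$ does not depend on the measured data, and no first
guess for $c$ is needed. If $\chi$ runs over the normalized indicator functions
of the cells of a grid, then the filters deliver the cell averages of $c-1$. We
prove no rate in (7.2), and we have not tested this procedure numerically. The
rate is probably slow, since the proof uses analytic continuation. Also, the
supremum in (7.1) may be expensive to evaluate.

For the line source, analytic continuation is used only to exclude a kernel. By
Theorem 2.2, any $q\in\mathcal Q$ which fits the exact data within $\varsigma$
in the norm $\|\cdot\|_T$ lies within $C\varsigma$ of the true potential in
$L_2(\Omega)$. It remains open to construct a convex functional for this problem
and to find explicit values of $T$ and $\ell$.

\end{document}
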